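\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\proofstep}[1]{\smallskip\noindent\textbf{\textit{#1}}}

\title{\bfseries Sparse graph alignment under adversarial edits,\\ down to the tree correlation threshold}
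\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the alignment of two sparse correlated Erd\H{o}s--R\'enyi graphs after an adversary has edited both of them. For constant mean degree $\lambda$ and correlation $s$, we prove that a linear program achieves partial alignment despite $\Omega(n)$ edits, whenever a one-sided correlation test exists on the associated Galton--Watson trees.

We then consider large degrees $\lambda=n^{o(1)}$ and any $s>\sqrt\alpha$, where $\alpha$ is Otter's constant. A second polynomial-time algorithm tolerates $\Omega(\sqrt\lambda)$ edits at every vertex, together with arbitrary changes inside a set of $\Omega(n)$ vertices. When there is no such set, it achieves exact recovery down to the information-theoretic threshold $\lambda s=\log n$. The order $\sqrt\lambda$ is the limit of tree-based methods: $3\sqrt\lambda\,n$ edits erase all the information they use.

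Both algorithms test trees of bounded depth, which the adversary can barely disturb, and amplify the outcome by a global optimization.
\end{abstract}

\section{Introduction}

\subsection{Aligning corrupted graphs}

In the correlated Erd\H{o}s--R\'enyi model with mean degree $\lambda$ and correlation $s\in(0,1]$, two graphs $G,G'$ on $[n]$ are sampled as follows. Let $p=\lambda/n$. Independently, each pair of vertices is an edge of both graphs with probability $ps$, of $G$ alone with probability $p(1-s)$, and of $G'$ alone with probability $p(1-s)$. Relabeling $G'$ by a uniform permutation $\pi^\star$ gives a graph $H$. An estimator $\hat\pi$ is judged by its overlap
\[
\ov(\hat\pi,\pi^\star):=\frac1n\,|\{u:\hat\pi(u)=\pi^\star(u)\}| .
\]

\subsubsection*{Correlation detection in trees}
For sparse graphs, efficient alignment is governed by a testing problem on pairs of rooted unlabeled trees of depth at most $d$. Under $\dP_{0,d}$ the trees are independent Galton--Watson trees with offspring $\Poi(\lambda)$. Under $\dP_{1,d}$ the roots share $\Poi(\lambda s)$ children, which carry independent pairs of law $\dP_{1,d-1}$. Each root also has $\Poi(\lambda(1-s))$ children of its own, which carry independent Galton--Watson trees. A \emph{one-sided test} is a sequence of sets $\cS_d$ with
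\[
\dP_{0,d}(\cS_d)\to0\qquad\text{and}\qquad\liminf_d\dP_{1,d}(\cS_d)>0 .
\]

The following is proved in Ganassali's thesis \cite[Chapters 6 and 7]{Gan22}, see also \cite{GML24,GMS24}. A one-sided test can exist only if $\lambda s>1$, and its existence implies that partial alignment is achievable in polynomial time. Let $\alpha\approx0.338$ be Otter's constant: the number of rooted unlabeled trees on $k$ vertices is equivalent to $Ck^{-3/2}\alpha^{-k}$ \cite{Ott48}. No one-sided test exists if $s\le\sqrt\alpha$, and one does if $s>\sqrt\alpha$ and $\lambda$ is large enough.

\subsubsection*{Adversarial edits}
The algorithm of \cite{Gan22} compares neighborhoods of depth $\Theta(\log n)$. These have polynomial size, so $o(n)$ edits can reach almost all those in the giant component, and the analysis no longer applies. We address the following question: \emph{can sparse graphs be aligned efficiently after a linear number of adversarial edits, and does this require more correlation?}

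Our adversary knows $G$, $H$ and $\pi^\star$. An \emph{edit} adds or deletes one edge in either graph, and we observe the edited graphs $\tG,\tH$. We let $\ed(v)$ be the number of edits incident to $v$ in $G$, plus the number incident to $\pi^\star(v)$ in $H$.

\subsection{Main results}

At constant degree, robustness costs nothing in the range of parameters.

\begin{theorem}[Constant degree]\label{thm:const}
Fix $(\lambda,s)$ such that a one-sided test exists. There are $\delta,c>0$ and a randomized polynomial-time algorithm with the following property. With high probability over $(G,H)$, for every choice of at most $\delta n$ edits, the algorithm returns a permutation with $\ov(\hat\pi,\pi^\star)\ge c$, with probability $1-o(1)$ over its own randomness.
\end{theorem}

For larger degrees we can quantify both the budget and the error.

\begin{definition}
The edits form a \emph{$\kappa$-corruption} if $\ed(v)\le\kappa\sqrt\lambda$ for all but at most $\kappa n$ vertices. The remaining vertices are called \emph{exceptional}.
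\end{definition}

Any set of at most $\frac12\kappa^2\sqrt\lambda\,n$ edits is a $\kappa$-corruption. So is an arbitrary rewriting, in each graph, of the subgraph induced by $\kappa n/2$ vertices.

\begin{theorem}[Large degree, above Otter's threshold]\label{thm:large}
Fix $s>\sqrt\alpha$. There are $\kappa,\lambda_0>0$, depending only on $s$, such that the following holds whenever $\lambda_0\le\lambda=n^{o(1)}$.
\begin{itemize}
\item[$(i)$] A polynomial-time algorithm returns, with high probability and for every $\kappa$-corruption, a permutation with
\[
1-\ov(\hat\pi,\pi^\star)\le\frac{100}{s}\cdot\frac{|\{v:\ed(v)>s\lambda/8\}|}{n}+e^{-s\lambda/40}.
\]
\item[$(ii)$] If $\lambda s\ge(1+\varepsilon)\log n$ for some fixed $\varepsilon>0$, a polynomial-time algorithm returns $\pi^\star$, with high probability and for every $\kappa$-corruption without exceptional vertices.
\end{itemize}
\end{theorem}

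The \emph{computation tree} of a vertex is the unlabeled rooted tree of the non-backtracking walks that start from it. Degree profiles, color refinement and likelihood-ratio message passing see a vertex only through this tree.

\begin{theorem}[Limit of tree-based methods]\label{thm:neg}
Let $\lambda_0\le\lambda=n^{o(1)}$, with $\lambda_0$ a large constant. There is an adversary making at most $3\sqrt\lambda\,n$ edits such that, for every $s$, any estimator that accesses $\tH$ only through the computation trees of its vertices has expected overlap $o(1)$.
\end{theorem}

\begin{remark}
The conditions on $(\lambda,s)$ in Theorem \ref{thm:large} match those of the uncorrupted problem. Exact recovery is impossible when $\lambda s\le(1-\varepsilon)\log n$ \cite{CK17}, and there is low-degree evidence of hardness below $\sqrt\alpha$ when $\lambda=n^{o(1)}$ \cite{DDL25}. Theorem \ref{thm:neg} concerns the stated class only. We do not claim that it extends to all polynomial-time algorithms.
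\end{remark}

\subsubsection*{Related work}
Without corruption, Mao, Wu, Xu and Yu \cite{MWXY23} reach Otter's threshold by counting trees, and Cheng, Wang and Ying \cite{CWY26} do so in time $n^{2+o(1)}$ for diverging polylogarithmic degrees. For polynomial degrees, any constant correlation suffices \cite{DL23}.

Ameen and Hajek \cite{AH24} study corrupted nodes from the information-theoretic side, and observe numerically that standard efficient methods are fragile. The closest work is that of Li \cite{Li25}, who asks for efficient robust matching algorithms. He gives one for dense Gaussian matrices of any constant correlation, corrupted on principal minors of size $o(n/\log^{20}n)$. Theorem \ref{thm:large} allows minors of linear size in sparse graphs. We know of no earlier efficient algorithm tolerating $\Omega(n)$ adversarial edits at constant degree.

In community detection, the corresponding question is whether the Kesten--Stigum threshold survives a linear number of edits. It was answered in \cite{MS16,DdNS21,MRW24}.

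\subsubsection*{Proof strategy}
The key idea comes from \cite{Gan22}: a test on trees can reject almost all false pairs while keeping many true ones. Moreover, the likelihood ratio is diagonal in a basis indexed by trees, and at large degree this yields Gaussian statistics of correlation $s^{|\tau|}$, one for each tree $\tau$. We use these tests at \emph{bounded} depth, where they are stable under edits. They leave each vertex with $\zeta n$ candidates, for a small constant $\zeta$.

The new step is to pass from $\zeta n$ candidates to a single one without looking deeper. We optimize over fractional matchings for Theorem \ref{thm:const}, and over orthogonal matrices for Theorem \ref{thm:large}. In both cases each vertex has bounded capacity, so a small set of edits has a small effect on the objective.

Several other ingredients are borrowed. The orientation argument of Lemma \ref{lem:orient} is in the spirit of the densest subgraph program of \cite{Cha00}. Section \ref{sec:mask} uses approximate message passing \cite{BM11}, whose stability under perturbations is exploited in \cite{IS24,Li25}. The orthogonal relaxation of quadratic assignment is classical \cite{FBR87}, and Grothendieck's inequality was brought to sparse inference in \cite{GV16}. The trace computation in Proposition \ref{prop:rankone} adapts one used by Pisier \cite{Pis14} for Gaussian matrices. The final correction step is a standard witness count \cite{YG13,MRT23}.

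\subsubsection*{Paper organization}
Section \ref{sec:prelim} gathers notations and tools. Theorem \ref{thm:const} is proved in Section \ref{sec:const}. Sections \ref{sec:mask} and \ref{sec:relax} prove Theorem \ref{thm:large}, and Section \ref{sec:neg} proves Theorem \ref{thm:neg}. Two combinatorial proofs are deferred to Appendix \ref{app}.

\section{Notations and preliminaries}\label{sec:prelim}

In the analysis we relabel $H$ so that $\pi^\star$ is the identity. We write $G_\cup$ and $G_\cap$ for the union and the intersection of $G$ and $G'$, and $N_G(u)$ for the set of neighbors of $u$. The matrices $A$ and $B$ are the adjacency matrices of $G$ and $G'$ minus their expectations. We denote by $\|\cdot\|$, $\|\cdot\|_F$ and $\circ$ the operator norm, the Frobenius norm and the entrywise product. The orthogonal group is $\mathrm O_n$. The parameters $\lambda,s$ are known, and algorithms use real arithmetic.

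We rely on three known facts.

\emph{Local convergence.} Let $1\le\lambda=n^{o(1)}$ and fix $r$. The depth-$r$ neighborhoods in $(G,G')$ of two given vertices are within total variation $n^{-1+o(1)}$ of two independent correlated pairs of trees, as the usual breadth-first exploration shows. By Chebyshev's inequality, the vertex average of a uniformly bounded function of these neighborhoods is, with high probability (w.h.p.), within $n^{-1/3}$ of its expectation on trees. For fixed $\lambda$, convergence in probability also holds for functions growing polynomially in the size of the neighborhood.

\emph{Convex concentration} \cite{Tal95}. Let $x$ be the concatenation of independent random vectors of norm at most $2$, and let $F$ be convex and $L$-Lipschitz. Then $\dP(F(x)\ge\dE F(x)+t)\le Ce^{-ct^2/L^2}$, with universal constants $C,c>0$.

\emph{Bilinear optimization over $\mathrm O_n$} \cite[Theorem 1.1 and the following remark]{NRV14}. Given a bilinear form $\Phi$ on real $n\times n$ matrices, one can compute in polynomial time $X,Y\in\mathrm O_n$ with $\Phi(X,Y)\ge\frac13\max_{\mathrm O_n\times\mathrm O_n}\Phi$.

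\section{Constant degree: a linear program built on tree tests}\label{sec:const}

In this section $(\lambda,s)$ is fixed, $\mu:=\lambda s>1$, and $0<c_0<\liminf_d\dP_{1,d}(\cS_d)$. Set
\[
K:=\Big\lceil\frac{128\mu}{(\mu-1)c_0^2}\Big\rceil,\qquad q:=\dP(\Poi(\mu)\ge K-1),\qquad\beta:=\frac{q(\mu-1)c_0^2}{128},
\]
and fix $\ell\ge1$ with $\mu^{2\ell}q\ge\mu-1$. The depth $d$ is a large constant chosen next, and $\delta$ is chosen last.

\subsection{Intuition, algorithm description}

A \emph{node} is a pair $(u,a)\in[n]^2$. It is \emph{true} if $u=a$ and \emph{false} otherwise. Consider two paths $(u_0,\dots,u_{2\ell})$ in $\tG$ and $(a_0,\dots,a_{2\ell})$ in $\tH$, and delete their edges. If the depth-$d$ neighborhoods of the midpoints $u_\ell$ and $a_\ell$ then form a pair of trees in $\cS_d$, we call the two paths a \emph{link} between the nodes $(u_0,a_0)$ and $(u_{2\ell},a_{2\ell})$. Links are taken up to reversal of both paths. At the node $(u_0,a_0)$, the link uses the \emph{left port} $u_1$ and the \emph{right port} $a_1$.

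Links between false nodes will behave like a forest, in which links are no more numerous than nodes. True nodes support many more. We therefore maximize the excess of links over nodes.

\begin{algo}\label{alg:lp}
Maximize $\sum_L y_L-\sum_{u,a}x_{ua}$ over nonnegative weights $x$ on nodes and $y$ on links, under two constraints:
\begin{itemize}
\item every row and every column of $x$ has sum at most $1$;
\item for every node $(u,a)$ and every left or right port at that node, the links using this port have total weight at most $x_{ua}$.
\end{itemize}
Independently, let each $u$ select $a$ with probability $x_{ua}/2$, and nothing with the remaining probability. Keep the selections whose target is selected only once, and complete them into a permutation.
\end{algo}

There are at most $n^{4\ell+2}$ links, so this takes polynomial time.

\subsection{Links between false nodes}

A \emph{chain} is a sequence of oriented links, repetitions allowed, in which each link starts at the node where the previous one ends. At that node the two links must use different left ports and different right ports.

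\begin{lemma}\label{lem:orient}
If a set $\mathcal L$ of links contains no chain of length $k$, then every feasible $(x,y)$ satisfies $\sum_{L\in\mathcal L}y_L\le\sum_{u,a}x_{ua}$.
\end{lemma}

\begin{proof}
For an oriented link $L$, let $h(L)<k$ be the length of the longest chain in $\mathcal L$ starting with $L$. Orient each link so that $h(L)\ge h(L^{-1})$. Suppose that $L_1$ and $L_2$ leave the same node and differ in both ports. Then $L_2$ may follow $L_1^{-1}$, and $L_1$ may follow $L_2^{-1}$. This gives the contradiction
\[
h(L_1)\ge h(L_1^{-1})>h(L_2)\ge h(L_2^{-1})>h(L_1).
\]
Hence any two links leaving $(u,a)$ share a port. Pairwise intersecting edges of a bipartite graph have a common endpoint, so all these links use one common port. Their total weight is thus at most $x_{ua}$.
\end{proof}

Let $\theta:=1/(20\ell\log(2\lambda))$, $k:=\lceil\theta\log n\rceil$ and $R:=4k\ell+3d+1$. A vertex is \emph{tree-like} if its ball of radius $R$ in $G_\cup$ has no cycle. Counting paths that end in a cycle, the expected number of other vertices is at most $(2R+1)^2(2\lambda)^{2R+1}=o(n)$.

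\begin{lemma}\label{lem:chain}
For $d$ large enough, w.h.p.\ the uncorrupted pair $(G,G')$ has no chain of length $k$ whose nodes are all false and whose first node consists of two tree-like vertices.
\end{lemma}

\begin{proof}
\proofstep{Step 1: extracting disjoint trees.}
Consider such a chain. Its two coordinates are non-backtracking walks of length $2k\ell$ from tree-like vertices, hence paths $P\subset G$ and $P'\subset G'$. Let $F=P\cup P'$. By the choice of $R$, the vertices within distance $d$ of $F$ induce a forest in $G_\cup$. Call \emph{pieces} the components of this forest once the edges of $F$ are deleted. Let $w_j\in P$ and $w'_j\in P'$ be the midpoints of the $j$-th link.

If $P$ and $P'$ meet, they meet along a segment, and each piece contains at most one vertex of $F$. We then discard the indices $j$ for which $w_j$ or $w'_j$ is an end of this segment. If $P$ and $P'$ are disjoint, at most one piece contains two vertices of $F$, one from each path. We then discard the indices with a midpoint in that piece. At most four indices are lost. For the others, the tested trees are the depth-$d$ neighborhoods of $w_j$ in $G-E(F)$ and of $w'_j$ in $G'-E(F)$. They meet $F$ only at their roots, and trees with distinct roots are disjoint.

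If $w_j=w'_j$ held for two indices, the paths would coincide between them, and the chain would contain a true node. So we lose at most one more index by requiring $w_j\ne w'_j$. Each remaining index shares a midpoint with at most two others. There is therefore a set $J$ of at least $(k-5)/3\ge k/4$ indices whose $2|J|$ trees are vertex-disjoint.

\proofstep{Step 2: first moment.}
The paths $P,P'$ can overlap in $O(k^3)$ ways. In each case $F$ is a forest with at most two components, so its expected number of labeled copies in $G_\cup$ is at most $n^2(2\lambda)^{4k\ell}$. There are at most $2^k$ choices of $J$.

Fix $P,P',J$ and the shapes of the $2|J|$ trees. All degrees are at most $\log n$ w.h.p., so we may assume that the total size $M$ of the trees is polylogarithmic. A shape $t$ with $i(t)$ vertices at depth less than $d$ has Galton--Watson probability
\[
\mathrm{GW}_d(t)=\lambda^{|t|-1}e^{-\lambda i(t)}/|\mathrm{Aut}(t)|,
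\]
and it has at most $n^{|t|-1}/|\mathrm{Aut}(t)|$ copies with a given root. In the relevant graph, the edges of the copy must be present. Its $i(t)$ inner vertices must also have no neighbor outside $F$ and the trees. All these conditions concern distinct pairs outside $E(F)$. Given $F\subset G_\cup$, the prescribed shapes thus occur with probability at most
\[
e^{\lambda M(M+|V(F)|)/n}\prod_t\mathrm{GW}_d(t)\le2\prod_t\mathrm{GW}_d(t).
\]
Summing over the shapes accepted by the test, the probability that a chain exists is at most
\[
o(1)+O(k^3)\,n^2\Big[2(2\lambda)^{4\ell}\,\dP_{0,d}(\cS_d)^{1/4}\Big]^k .
\]
For large $d$ the bracket is at most $e^{-3/\theta}$, and the bound is $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:const}}

\begin{proof}
Fix $d$ such that Lemma \ref{lem:chain} holds and $\dP_{1,d}(\cS_d)\ge c_0$. A vertex is \emph{clean} if it is tree-like and no vertex within distance $2\ell+d$ of it in $G_\cup$ is incident to an edit. At a node with two clean coordinates, the links are the same before and after the edits.

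Let $V$ be the sum of the $G_\cup$-degrees of the unclean vertices. By local convergence, the squared volumes of the balls of radius $2\ell+d$ sum to $O(n)$. At most $2\delta n$ vertices are incident to an edit, so the Cauchy--Schwarz inequality gives $V\le(C\sqrt\delta+o(1))n$ for every choice of edits. We take $\delta\le\beta/4$ so small that $V\le\beta n/4$.

\proofstep{Step 1: the optimum is large.}
A \emph{hub} is a vertex of degree at least $K$ in $G_\cap$. Since $\dP(\Poi(\mu)\ge K)\le\mu q/K\le\beta$, there are at most $(\beta+o(1))n$ hubs. Let $N(u,w)$ count the paths of length $2\ell$ in $G_\cap$ that start with $u,w$ and end at a hub, and set
\[
N_0:=\frac{8\mu^{2\ell}q}{(\mu-1)c_0}.
\]
A path $P=(u_0,\dots,u_{2\ell})$ of $G_\cap$ is \emph{good} if both ends are hubs, $(P,P)$ is a link of $(G,G')$, and both $N(u_0,u_1)$ and $N(u_{2\ell},u_{2\ell-1})$ are at most $N_0$.

There are $(\mu^{2\ell}+o(1))n$ oriented paths of length $2\ell$ in $G_\cap$. In the local limit, independent correlated pairs of trees hang from the vertices of such a path. Both ends are hubs with probability $q^2$. Given this, the test accepts with probability at least $c_0$, and
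\[
\dE N(u_0,u_1)=1+\sum_{i=1}^{2\ell-1}\mu^{2\ell-i}q\le\frac{2\mu^{2\ell}q}{\mu-1}=\frac{c_0N_0}{4}.
\]
By Markov's inequality the path is good with probability at least $q^2c_0/2$. The number of unoriented good paths is therefore at least
\[
(\mu^{2\ell}q^2c_0/4-o(1))\,n=(4\beta-o(1))N_0\,n .
\]

Set $x_{uu}=1$ for every hub, and $y_{(P,P)}=1/N_0$ for every good path with clean ends. This solution is feasible. The good paths with an unclean end would have carried weight at most $V$. So the optimum is at least $(3\beta-o(1))n-V\ge2\beta n$.

\proofstep{Step 2: a large value forces weight on true nodes.}
Let $(x,y)$ be optimal. The links at a node $(u,a)$ have total weight at most $\min(\deg_{\tG}u,\deg_{\tH}a)\,x_{ua}$. By the row and column constraints, the links at nodes with an unclean coordinate weigh at most $2V+2\delta n\le\beta n$. The links at clean true nodes weigh at most
\[
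\sum_u\deg_G(u)\,x_{uu}\le(\lambda+1)\sqrt{n\,\Tr x}.
\]
All other links join clean false nodes. By Lemmas \ref{lem:chain} and \ref{lem:orient}, they weigh at most $\sum_{u,a}x_{ua}$. Hence $2\beta n\le\beta n+(\lambda+1)\sqrt{n\,\Tr x}$, that is, $\Tr x\ge\beta^2n/(\lambda+1)^2$.

\proofstep{Step 3: rounding.}
With probability at least $x_{uu}/4$, the vertex $u$ selects $u$ and no other vertex does. One selection changes the number of these events by at most $2$. The bounded differences inequality concludes the proof, with $c=\beta^2/(5(\lambda+1)^2)$.
\end{proof}

\section{The high-degree regime: stable tree statistics}\label{sec:mask}

From now on $s>\sqrt\alpha$ is fixed and $\lambda_0\le\lambda=n^{o(1)}$. We write $o_\lambda(1)$ for a quantity that can be made arbitrarily small by taking $\lambda_0$, and then $n$, large enough.

\begin{definition}
An \emph{$(m,\zeta)$-mask} is a matrix of the form $W_{ua}=\one_{(c(u),c'(a))\in\cS}$, where $c,c':[n]\to[m]$ and $\cS\subset[m]^2$, with at most $\zeta n$ ones in each row.
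\end{definition}

\begin{proposition}\label{prop:mask}
For every $\zeta\in(0,1)$ there are $m,\kappa_0,\lambda_0$ and a polynomial-time algorithm which, w.h.p.\ and for every $\kappa_0$-corruption, returns an $(m,\zeta)$-mask with $\Tr W\ge(1-2\zeta)n$.
\end{proposition}

\subsection{A test in the Gaussian approximation}

Let $f_0\equiv1$ and $k_1=1$, and consider maps $f_i:\dR^{k_i}\to\dR^{k_{i+1}}$ for $1\le i<t$. They define centered Gaussian pairs $(Z_i,Z'_i)$, $1\le i\le t$, by
\begin{equation}\label{eq:se}
\begin{aligned}
\dE Z_{i+1}Z_{i+1}^\top=\dE Z'_{i+1}Z_{i+1}'^\top&=\dE f_i(Z_i)f_i(Z_i)^\top,\\
\dE Z_{i+1}Z_{i+1}'^\top&=s\,\dE f_i(Z_i)f_i(Z'_i)^\top .
\end{aligned}
\end{equation}
The next lemma is a smooth, finite version of the diagonalization in \cite[Chapter 7]{Gan22}. It is the only place where $s>\sqrt\alpha$ is used.

\begin{lemma}\label{lem:gauss}
For every $\xi>0$ there are $t$, smooth compactly supported maps $f_1,\dots,f_{t-1}$, a coloring $\col:\dR^{k_t}\to[m]$ and a set $\cS\subset[m]^2$ with the following properties. The boundaries of the color classes are null for the law of $Z_t$. The event $(\col(Z_t),\col(Z'_t))\in\cS$ has probability greater than $1-\xi$. It has probability less than $\xi$ if $Z'_t$ is replaced by an independent copy of $Z_t$.
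\end{lemma}

\begin{proof}
Let $\cT_i$ be the set of rooted unlabeled trees with at most $t$ vertices and depth at most $i-1$. We index the coordinates of $\dR^{k_i}$ by $\cT_i$. Suppose that the root of $\tau\in\cT_{i+1}$ has $N_\sigma$ children carrying the tree $\sigma$. We first take
\[
f_i(z)_\tau=\prod_{\sigma\in\cT_i}h_{N_\sigma}(z_\sigma),
\]
where the $h_j$ are the orthonormal Hermite polynomials. Recall that $\dE h_j(g)h_{j'}(g')=\rho^j\one_{j=j'}$ for standard Gaussians of correlation $\rho$, and that $|\tau|=1+\sum_\sigma N_\sigma|\sigma|$. By induction, $Z_i$ and $Z'_i$ are standard, with diagonal cross-covariance $(s^{|\tau|})_{\tau\in\cT_i}$.

Let $Q(z,z'):=\sum_{\tau\in\cT_t}s^{|\tau|}z_\tau z'_\tau$ and $v_t:=\sum_{\tau\in\cT_t}s^{2|\tau|}$. For the correlated pair, $Q$ has mean $v_t$ and variance at most $2v_t$. For an independent pair, it has mean $0$ and variance $v_t$. Both errors of the test $\{Q>v_t/2\}$ are thus at most $8/v_t$. The set $\cT_t$ contains all trees with at most $t$ vertices and $s^2>\alpha$, so $v_t\to\infty$. We fix $t$ with $8/v_t<\xi$.

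As color classes, take the cells of a fine grid on a large cube, together with the complement of the cube. Let $\cS$ consist of the pairs of classes whose product lies in the open set $\{Q>v_t/2\}$. Both errors remain below $\xi$ if the cube is large and the grid is fine.

Finally, multiply each $f_i$ by $\chi(z/r)$, where $\chi$ is a smooth compactly supported function equal to $1$ near $0$. As $r\to\infty$, induction and dominated convergence show that the covariances \eqref{eq:se} converge to the previous ones. For large $r$, the vector $Z_t$ is nondegenerate and both strict inequalities persist.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mask}}

Apply Lemma \ref{lem:gauss} with $\xi=\zeta^2/4$, and let $J_i$ be the expected Jacobian of $f_i$ at $Z_i$. For a vector-valued function $x$ on $[n]$, define
\[
(\mathbf Ax)(v):=\frac1{\sqrt\lambda}\Big(\sum_{w\in N_G(v)}x(w)-p\sum_{w\in[n]}x(w)\Big),\qquad
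\D(x):=\frac1n\sum_v\min(|x(v)|,1).
\]
Define $\widetilde{\mathbf A}$ in the same way from $\tG$.

\begin{algo}\label{alg:mask}
Compute $y_1=\widetilde{\mathbf A}1$ and, for $1\le i<t$,
\[
y_{i+1}=\widetilde{\mathbf A}f_i(y_i)-J_if_{i-1}(y_{i-1}).
\]
Set $c(u)=\col(y_t(u))$, and obtain $c'$ from $\tH$ in the same way. Form the matrix $W_{ua}=\one_{(c(u),c'(a))\in\cS}$, and set to zero every row with more than $\zeta n$ ones.
\end{algo}

Rows of the same color are equal, so the output is an $(m,\zeta)$-mask.

\begin{proof}[Proof of Proposition \ref{prop:mask}]
In this proof, constants may depend on the $f_i$.

\proofstep{Step 1: statistics on trees.}
For a rooted tree $T$ whose children carry the subtrees $T_w$, define
\[
z_{i+1}(T):=\frac1{\sqrt\lambda}\Big(\sum_wf_i(z_i(T_w))-\lambda b_i\Big),
\]
where $b_i$ is the Galton--Watson expectation of $f_i(z_i)$. For a correlated pair of trees, $(z_{i+1}(T),z_{i+1}(T'))$ is a centered compound Poisson vector with jumps $O(\lambda^{-1/2})$. Its covariance is given by \eqref{eq:se}, with $(z_i(T),z_i(T'))$ in place of $(Z_i,Z'_i)$. By induction and the central limit theorem, $(z_i(T),z_i(T'))$ converges in law to $(Z_i,Z'_i)$ as $\lambda\to\infty$.

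Let $z_i(v)$ be the value of $z_i$ on the computation tree of $v$ in the uncorrupted graph $G$. Let $z_i(w\to v)$ be its value on the computation tree of $w$ deprived of the branch through $v$. Color the vertices by $\col(z_t(v))$, and do the same in $G'$. By local convergence, for $\lambda_0$ large, these \emph{reference colors} are accepted by $\cS$ for at least $(1-\xi)n$ true pairs and for at most $\xi n^2$ pairs in total.

\proofstep{Step 2: the tree statistics almost satisfy the recursion.}
We have $z_1=\mathbf A1$. We claim that w.h.p., for $1\le i<t$,
\begin{equation}\label{eq:res}
\D\big(\mathbf Af_i(z_i)-J_if_{i-1}(z_{i-1})-z_{i+1}\big)=o_\lambda(1).
\end{equation}
The vertex average of $f_i(z_i)$ is within $O(n^{-1/3})$ of $b_i$. Hence, up to a uniform error $o(1)$,
\[
(\mathbf Af_i(z_i))(v)-z_{i+1}(v)=\frac1{\sqrt\lambda}\sum_{w\in N_G(v)}\big[f_i(z_i(w))-f_i(z_i(w\to v))\big].
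\]
By definition,
\[
z_i(w)-z_i(w\to v)=\frac{f_{i-1}(z_{i-1}(v\to w))}{\sqrt\lambda}=\frac{f_{i-1}(z_{i-1}(v))}{\sqrt\lambda}+O(1/\lambda).
\]
Taylor's formula therefore turns the previous right-hand side into
\[
\Big(\frac1\lambda\sum_{w\in N_G(v)}\nabla f_i(z_i(w\to v))\Big)f_{i-1}(z_{i-1}(v))+O\big(\deg_G(v)\lambda^{-3/2}\big).
\]
On a Galton--Watson tree, the matrix in parentheses has mean $J_i+o_\lambda(1)$ and variance $O(1/\lambda)$. Local convergence gives \eqref{eq:res}.

\proofstep{Step 3: stability.}
For $x\in\{0,\pm1\}^n$ and $x'\in\{\pm1\}^n$, the variable $x'^\top Ax$ is a sum of independent centered terms bounded by $2$, of total variance at most $2\lambda\|x\|_1$. Bernstein's inequality and a union bound over the $6^n$ choices show that w.h.p.
\begin{equation}\label{eq:cut}
\|Ax\|_1\le C\big(\sqrt{\lambda n\|x\|_1}+n\big)
\end{equation}
for all such $x$. Averaging over level sets and using concavity extends \eqref{eq:cut} to all $x\in[-1,1]^n$. Thus, for every function $x$ bounded by a constant and every $\kappa_0$-corruption,
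\[
\D(\mathbf Ax)\le C\big(\sqrt{\D(x)}+\lambda^{-1/2}\big),\qquad\D\big((\widetilde{\mathbf A}-\mathbf A)x\big)\le C\kappa_0 .
\]
The second bound holds because a non-exceptional vertex has at most $\kappa_0\sqrt\lambda$ edits.

Let $\delta_i:=\D(y_i-z_i)$, with $\delta_0=0$. The $f_i$ are bounded and Lipschitz. Comparing Algorithm \ref{alg:mask} with \eqref{eq:res}, we get $\delta_1\le C\kappa_0$ and
\[
\delta_{i+1}\le C\big(\kappa_0+\sqrt{\delta_i}+\delta_{i-1}\big)+o_\lambda(1).
\]
So $\delta_t$ is arbitrarily small for $\kappa_0$ small and $\lambda_0$ large, uniformly over corruptions.

\proofstep{Step 4: the mask.}
Choose $\rho\in(0,1)$ such that $Z_t$ is within $\rho$ of a class boundary with probability less than $\xi/4$. For $\lambda_0$ large, w.h.p.\ at most $\xi n/2$ of the $z_t(v)$ are that close to a boundary. Once $\delta_t\le\rho\xi/2$, the coloring $c$ differs from the reference coloring on at most $\xi n$ vertices. The same holds for $c'$.

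Before rows are removed, $W$ thus has trace at least $(1-3\xi)n\ge(1-\zeta)n$ and at most $3\xi n^2\le\zeta^2n^2$ ones. At most $\zeta n$ rows are removed, which proves the proposition.
\end{proof}

\section{From a mask to an alignment}\label{sec:relax}

\subsection{The masked objective has almost rank one}

Relaxing permutations to orthogonal matrices normally loses the alignment, since the optimum depends only on the two spectra. A mask removes this freedom.

\begin{proposition}\label{prop:rankone}
There is a universal constant $C$ such that, for fixed $m$ and $\zeta\in(0,1)$, the following holds w.h.p. For every $(m,\zeta)$-mask $W$ and all $X,Y\in\mathrm O_n$,
\[
\Big|\big\langle A,(W\circ X)B(W\circ Y)^\top\big\rangle-sp\,\Tr(W\circ X)\Tr(W\circ Y)\Big|\le\big(C\sqrt\zeta+o_\lambda(1)\big)\lambda n .
\]
\end{proposition}

Uniformity in $W$ matters, because our mask depends on the graphs and on the adversary. The proof uses the following count, established in Appendix \ref{app:walk}. The \emph{support} of a walk $\gamma$ is the graph formed by its edges, and $e(\gamma)$ is their number.

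\begin{lemma}\label{lem:walk}
Let $D\ge1$, $p'\in(0,1)$ and $r\ge1$ satisfy $2rp'\le De^{-r}$. Let $R_1,\dots,R_{2r}\subset[n]$ satisfy $p'|R_i|\le D$. Consider the closed walks $\gamma_0,\dots,\gamma_{2r}=\gamma_0$ in the complete graph such that $\gamma_i\in R_i$ for $i\geq 1$, every edge of the support is used at least twice, and every vertex has at most $D$ neighbors in each $R_i$ in the support. Then
\[
\sum_\gamma p'^{\,e(\gamma)}\le n(216D)^r .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rankone}]
Fix a mask $W$, and write $\bar X=W\circ X$ and $\bar Y=W\circ Y$. The rows of $\bar X$ of a given color form a submatrix of $X$ padded with zeros. Hence
\begin{equation}\label{eq:schur}
\|\bar X\|\le\sqrt m,\qquad\|\bar X\|_F\le\sqrt n .
\end{equation}
Let $Q_{X,Y}:=\sum_{u,v,a,b}A_{uv}B_{ab}\bar X_{ua}\bar Y_{vb}$, let $\varrho:=p(s-p)=\dE A_{12}B_{12}$, and set
\[
\Delta_W:=\max_{X,Y\in\mathrm O_n}\big(Q_{X,Y}-\varrho\,\Tr\bar X\,\Tr\bar Y\big).
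\]
By the symmetry $X\mapsto-X$, this is also the maximum of the absolute value. Replacing $\varrho$ by $sp$ costs at most $\lambda^2=o(\lambda n)$. Steps 1 to 3 show that $\dE\Delta_W\le(C\sqrt\zeta+o_\lambda(1))\lambda n$.

\proofstep{Step 1: diagonal terms.}
The terms with $\{a,b\}=\{u,v\}$ contribute
\[
\sum_{u\ne v}A_{uv}B_{uv}\bar X_{uu}\bar Y_{vv}+\sum_{u\ne v}A_{uv}B_{uv}\bar X_{uv}\bar Y_{vu}.
\]
By \eqref{eq:schur}, the second sum is at most $n$ in absolute value. The first differs from $\varrho\,\Tr\bar X\,\Tr\bar Y$ by at most
\[
\lambda+\max_{x,x'\in\{\pm1\}^n}\sum_{u\ne v}(A_{uv}B_{uv}-\varrho)x_ux'_v .
\]
The variables $A_{uv}B_{uv}$ are bounded and have variance at most $p$. By Bernstein's inequality, this maximum has expectation at most $Cn\sqrt\lambda$.

\proofstep{Step 2: decoupling and pruning.}
The other terms have the form $\sum_{e\ne e'}A_eB_{e'}k_{ee'}(X,Y)$, where $e,e'$ are unordered pairs. This is four times the average, over a uniform set $\mathcal J$ of pairs, of the sum restricted to $e\in\mathcal J$ and $e'\notin\mathcal J$. In a restricted sum we may replace $B$ by a copy independent of $A$. The restricted sum is then a conditional expectation of the full sum over all $e,e'$. We apply Jensen's inequality, and apply it again to subtract an independent copy from each matrix. The expected maximum is then at most
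\[
4\,\dE\max_{X,Y}\langle S,\bar XS'\bar Y^\top\rangle .
\]
Here $S,S'$ are independent Erd\H{o}s--R\'enyi adjacency matrices of density $p'=2p(1-p)$, with independent uniform signs on the edges.

Obtain $\hat S$ from $S$ by deleting the edges at vertices of degree greater than $4\lambda$. View the rows of $W$ as subsets of $[n]$; at most $m$ of them are distinct. Obtain $\hat S'$ from $S'$ by deleting the edges at vertices with more than $4\zeta\lambda$ neighbors in some row. These operations ignore the signs.

By Chebyshev's inequality, a given vertex is pruned with probability at most $m/(2\zeta\lambda)$. By Cauchy--Schwarz, both $\dE\|S-\hat S\|_F^2$ and $\dE\|S'-\hat S'\|_F^2$ are at most $C\lambda n\sqrt{m/(\zeta\lambda)}$. In view of \eqref{eq:schur}, pruning changes the maximum by at most
\[
m\big(\|S-\hat S\|_F\|S'\|_F+\|S\|_F\|S'-\hat S'\|_F\big),
\]
whose expectation is $o_\lambda(1)\lambda n$.

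\proofstep{Step 3: the trace method.}
Let $M$ be the symmetric $n^2\times n^2$ matrix with entries
\[
M_{(u,a),(v,b)}=W_{ua}\hat S_{uv}\hat S'_{ab}W_{vb}.
\]
The pruned maximum is at most $n\|M\|$. Take $r=\lfloor\frac12\log n\rfloor$ and expand $\dE\Tr M^{2r}$ over pairs of closed walks $(\gamma,\gamma')$.

Because of the signs, a pair contributes only if each walk uses each of its edges an even number of times. The supports must obey the degree bounds enforced by pruning, and $\gamma'_i$ must lie in row $\gamma_i$ of $W$. The contribution is then at most $p'^{\,e(\gamma)+e(\gamma')}$. For fixed $\gamma$, we sum over $\gamma'$ by Lemma \ref{lem:walk}, with these rows as the sets $R_i$ and $D=4\zeta\lambda$. We then sum over $\gamma$, with $R_i=[n]$ and $D=4\lambda$. The assumptions of the lemma hold for $\lambda_0$ and $n$ large. This gives
\[
\dE\Tr M^{2r}\le n^2(864\lambda)^{2r}\zeta^r,
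\]
and therefore $\dE\|M\|\le C\sqrt\zeta\,\lambda$.

\proofstep{Step 4: all masks at once.}
Let $x=(A_e,B_e)_e$. By \eqref{eq:schur}, each $Q_{X,Y}$ is a quadratic form in $x$ with $|Q_{X,Y}|\le m|x|^2$. Also $|\varrho\,\Tr\bar X\,\Tr\bar Y|\le\lambda n$. Consequently
\[
F(x):=\big(\Delta_W+m|x|^2+\lambda n\big)^{1/2}
\]
is a maximum of functions $(x^\top\Sigma x+b)^{1/2}$ with $b\ge0$ and $0\preceq\Sigma\preceq2m\,\mathrm{Id}$. It is thus convex and $\sqrt{2m}$-Lipschitz.

By convex concentration, $F\le(\dE F^2)^{1/2}+\lambda^{1/4}\sqrt n$ except with probability $Ce^{-c\sqrt\lambda\,n/m}$. There are at most $m^{2n}2^{m^2}$ masks, so for $\lambda_0$ large this holds w.h.p.\ for all of them. Since $\dE F^2\le Cm\lambda n$, squaring gives
\[
\Delta_W\le\dE\Delta_W+m\big(\dE|x|^2-|x|^2\big)+C\sqrt m\,\lambda^{3/4}n .
\]
The middle term does not depend on $W$, and it is $o(\lambda n)$ w.h.p.
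\end{proof}

\subsection{Algorithm description}

Given a partial map $\varphi:[n]\to[n]$ and a level $h$, a \emph{correction round} defines a new partial map. It sends $u$ to $a$ if $a$ is the only vertex such that
\[
\deg_{\tH}(a)\le4\lambda\qquad\text{and}\qquad|\{v\in N_{\tG}(u):\varphi(v)\in N_{\tH}(a)\}|\ge4h .
\]
An \emph{error} of $\varphi$ is a vertex where it is wrong or undefined. The next lemma is proved in Appendix \ref{app:clean}.

\begin{lemma}\label{lem:clean}
Let $\lambda^{2/3}\le h\le\lambda$ and $n_h:=h^2n/(800\lambda^2)$. Define
\[
R_h:=\{v:\ed(v)>h\},\qquad L_h:=\{v:\deg_{G_\cap}(v)<6h\ \text{ or }\ \deg_{G'}(v)>3\lambda\},
\]
and $b_h:=|L_h|+(1+3\lambda/h)|R_h|$. For $\lambda_0$ large, the following holds w.h.p.\ for all edits such that $2b_h\le n_h$. From any partial map with at most $n_h$ errors, $\lceil\log_2n\rceil+1$ correction rounds lead to at most $2b_h$ errors.
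\end{lemma}

\begin{algo}\label{alg:main}\leavevmode
\begin{enumerate}
\item Compute $W$ with Algorithm \ref{alg:mask}.
\item In copies of $\tG$ and $\tH$, delete the edges at vertices of degree greater than $3\lambda$. Subtract $p$ from the off-diagonal entries of their adjacency matrices to get $\hat A,\hat B$. Set
\[
\Phi(X,Y):=\frac1{s\lambda n}\big\langle\hat A,(W\circ X)\hat B(W\circ Y)^\top\big\rangle .
\]
\item Compute $X_0,Y_0\in\mathrm O_n$ with $\Phi(X_0,Y_0)\ge\frac13\max\Phi$. By a singular value decomposition, compute a maximizer $Y_1\in\mathrm O_n$ of the linear form $\Phi(X_0,\cdot)$.
\item Set $\varphi(u)=a$ whenever $|(Y_1)_{ua}|>3/4$.
\item Run $\lceil\log_2n\rceil+1$ correction rounds at level $h=s\lambda/8$. Keep the values taken only once, and complete them into a permutation.
\end{enumerate}
\end{algo}

\subsection{Proof of Theorem \ref{thm:large}}

\begin{proof}
Let $\eta:=10^{-7}s^2$. Choose $\zeta\le\eta$ such that $C\sqrt\zeta\le s\eta/2$, with $C$ from Proposition \ref{prop:rankone}. Proposition \ref{prop:mask} then fixes $m$ and $\kappa_0$. Finally we take $\kappa\le\kappa_0$ small and $\lambda_0$ large.

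\proofstep{Step 1: the edits barely move the objective.}
Let $U$ consist of the exceptional vertices and the vertices with $\deg_G(v)>2\lambda$. It contains every vertex pruned in $\tG$. The matrices $\hat A$ and $A$ differ on at most $\kappa\sqrt\lambda\,n$ pairs avoiding $U$, and on at most $\sum_{v\in U}(\deg_G(v)+3\lambda)$ pairs meeting $U$. Applying \eqref{eq:cut} to the all-ones vector gives $\sum_v|\deg_G(v)-\lambda|\le Cn\sqrt\lambda$. Therefore
\[
\|\hat A-A\|_F^2\le C(\kappa+\lambda^{-1/2})\lambda n .
\]
The same holds for $B$, and w.h.p.\ $\|A\|_F^2,\|B\|_F^2\le2\lambda n$. By \eqref{eq:schur}, replacing $(\hat A,\hat B)$ by $(A,B)$ changes $\Phi$ by at most $Cm(\kappa+\lambda^{-1/2})^{1/2}/s$. Write $\psi(X):=\Tr(W\circ X)/n\in[-1,1]$. Proposition \ref{prop:rankone} now yields
\begin{equation}\label{eq:rankone}
|\Phi(X,Y)-\psi(X)\psi(Y)|\le\eta\qquad\text{for all }X,Y\in\mathrm O_n .
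\end{equation}

\proofstep{Step 2: rounding.}
Since $\psi(\mathrm{Id})\ge1-2\zeta$, we have $\max\Phi\ge0.9$. By \eqref{eq:rankone}, $|\psi(X_0)|\ge0.3-\eta\ge1/4$. Comparing $Y_1$ with $\pm\mathrm{Id}$ in \eqref{eq:rankone} then gives $|\psi(Y_1)|\ge1-2\zeta-8\eta$. Hence
\[
\sum_u\big(1-|(Y_1)_{uu}|\big)\le10\eta n .
\]
A row of $Y_1$ has at most one entry larger than $3/4$ in absolute value. So $\varphi$ is well defined, and it has at most $40\eta n$ errors.

\proofstep{Step 3: proof of $(i)$.}
For $h=s\lambda/8$ we have $n_h=s^2n/51200\ge40\eta n$. By Chernoff's bound, a vertex lies in $L_h$ with probability at most $2e^{-s\lambda/33}$. Hence $|L_h|\le\frac14ne^{-s\lambda/40}$ w.h.p.; this follows from local convergence if $\lambda\le\log n$, and from Markov's inequality otherwise. All vertices of $R_h$ are exceptional, so $|R_h|\le\kappa n$ and $2b_h\le n_h$.

Lemma \ref{lem:clean} leaves at most $2b_h$ errors. When we pass to a permutation, each wrong value removes at most one correct value. The final number of errors is thus at most
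\[
4b_h\le\frac{100}{s}|R_h|+ne^{-s\lambda/40}.
\]

\proofstep{Step 4: proof of $(ii)$.}
We start from the output of $(i)$, and run $\lceil\log_2n\rceil+1$ further rounds at level $h=\lambda^{2/3}$. With no exceptional vertices, $R_h$ is empty, and the initial number of errors is at most $ne^{-s\lambda/40}\le n_h$. Moreover,
\[
\dP(\deg_{G_\cap}(v)<6h)\le e^{-(1-o(1))s\lambda},\qquad\dP(\deg_{G'}(v)>3\lambda)\le e^{-1.2\lambda}.
\]
Both probabilities are $o(1/n)$, so $L_h$ is empty w.h.p. Then $b_h=0$, and Lemma \ref{lem:clean} gives exact recovery.
\end{proof}

\section{The limit of tree-based methods}\label{sec:neg}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Let $r$ be an even integer closest to $\lambda$, and let $\Delta:=\sum_v|\deg_{G'}(v)-r|$. W.h.p.\ $\sum_v(\deg_{G'}(v)-\lambda)^2=(1+o(1))\lambda n$, so that $\Delta\le1.2\sqrt\lambda\,n$. If this last inequality fails, the adversary does nothing. Otherwise it makes $G'$ regular, as follows.

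First, as long as some vertex has degree above $r$, it deletes an edge at that vertex. This takes at most $\Delta$ edits and never increases $\sum_v|\deg(v)-r|$. The remaining deficiency $\sum_v(r-\deg(v))$ is even and at most $\Delta$. The graph still has more than $2r(r+1)$ edges.

Next, it picks two deficient vertices $u,v$, taking $u=v$ if only one is left. Some edge $\{w,w'\}$ avoids $u$, $v$ and their neighbors. The adversary replaces it by $\{u,w\}$ and $\{v,w'\}$. This lowers the deficiency by $2$ at the cost of three edits. Repeating the operation gives an $r$-regular graph after at most $\frac52\Delta\le3\sqrt\lambda\,n$ edits in total.

All computation trees of $\tH$ are now the $r$-regular tree. Conditionally on $(G,G')$, the input of the estimator therefore does not depend on the uniform permutation $\pi^\star$, and its expected overlap is $1/n$.
\end{proof}

\section{Conclusion and research directions}

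Tree tests of bounded depth are enough for sparse graph alignment, and the resulting algorithms withstand an adversary without requiring more correlation. Theorems \ref{thm:large} and \ref{thm:neg} identify $\sqrt\lambda\,n$ as the scale at which the information in computation trees can be destroyed, but they leave the constant open. It would also be interesting to strengthen Theorem \ref{thm:const} so that the algorithm reports a set of matches that are almost all correct.

\appendix
\section{Postponed proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:walk}}\label{app:walk}

\begin{proof}
Let $c$ be the number of edges of the support, minus its number of vertices, plus one. Repeatedly delete the leaves other than $\gamma_0$. The deleted edges are \emph{pendant}, and what remains is the \emph{core}.

In the core, $\sum_v(\deg(v)-2)=2c-2$, and only $\gamma_0$ can have degree below $2$. So all core degrees are at most $2c+2$. A pendant edge is a bridge, which the walk crosses alternately outwards (away from $\gamma_0$) and inwards.

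We give each step of the walk one of six labels:
\begin{enumerate}
\item first visit to a vertex, through a pendant edge;
\item first visit to a vertex, through a core edge;
\item first use of an edge leading to a vertex already visited;
\item outward step along a pendant edge already used;
\item inward step along a pendant edge;
\item step along a core edge already used.
\end{enumerate}
Exactly $c$ steps have label 3, and their edges belong to the core. For every edge, at most half of its crossings have a label in $\{1,2,3,4\}$. There are thus at most $r$ such steps.

Fix $\gamma_0$ and the sequence of labels. We sum over the walks one step at a time, charging a factor $p'$ at the first use of each edge. Given the past, a step of label 1 or 2 has total weight at most $p'|R_i|\le D$. A step of label 3 has weight at most $2rp'\le De^{-r}$. A step of label 4 has at most $D$ choices, by the degree assumption. A step of label 5 has one choice, namely the edge through which the current vertex was first reached. A step of label 6 has at most $2c+2$ choices, since the past labels identify the core edges already used.

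As $D\ge1$, the total weight is at most
\[
D^r\big(e^{-c}(2c+2)^2\big)^r\le(6D)^r .
\]
There are $n$ choices of $\gamma_0$ and at most $36^r$ sequences of labels, which proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{lem:clean}}\label{app:clean}

\begin{proof}
We use two properties of the uncorrupted graphs. First, w.h.p.\ any two vertices have at most two common neighbors in $G_\cup$, because $n^5(2p)^6\to0$.

Second, w.h.p.\ every nonempty set of $j\le2n_h$ vertices spans fewer than $hj/6$ edges of $G$. Indeed, since $h\ge12$, the probability that this fails for a given $j$ is at most
\[
\Big[\frac{en}{j}\Big(\frac{3e\lambda j}{hn}\Big)^{h/6}\Big]^j\le\Big(\frac{9e^3\lambda^2j}{h^2n}\Big)^j\le\Big(\frac{j}{4n_h}\Big)^j ,
\]
and these bounds sum to $o(1)$.

\proofstep{Step 1: a fixed set of bad vertices.}
Say that $u$ is \emph{attracted} by $a\in R_h$ if $\deg_{\tH}(a)\le4\lambda$ and $|N_G(u)\cap N_{\tH}(a)|\ge2h$. If $a$ attracted $j=\lceil3\lambda/h\rceil$ vertices, the first property would give
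\[
\deg_{\tH}(a)\ge2hj-j(j-1)\ge6\lambda-(3\lambda^{1/3}+1)^2>4\lambda .
\]
So each $a$ attracts at most $3\lambda/h$ vertices. Let $\mathcal B$ be the union of $L_h$, $R_h$ and the attracted vertices. Then $|\mathcal B|\le b_h$.

\proofstep{Step 2: one round.}
Let $E$ be the set of errors of $\varphi$, with $|E|\le n_h$. Take $u\notin\mathcal B$ with at most $h$ neighbors in $E$ in the graph $G$. Then $\deg_{\tH}(u)\le4\lambda$, and the count for the pair $(u,u)$ is at least $6h-h-h=4h$.

Now let $a\ne u$ satisfy $\deg_{\tH}(a)\le4\lambda$. The count for $(u,a)$ is at most $|N_G(u)\cap N_{\tH}(a)|+2h$. If $a\in R_h$, this intersection has fewer than $2h$ elements because $u$ is not attracted. Otherwise it has at most $2+h<2h$ elements. Hence the round maps $u$ correctly.

At most $|E|/2$ vertices have more than $h$ neighbors in $E$. Otherwise $E$ is nonempty, and we can pick a set $E'$ of $\lfloor|E|/2\rfloor+1$ such vertices. The set $E\cup E'$ has at most $\min(2n_h,3|E'|)$ vertices and spans more than $h|E'|/2$ edges. This contradicts the second property.

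One round thus leaves at most $|\mathcal B|+|E|/2\le n_h$ errors. After $\lceil\log_2n\rceil+1$ rounds, fewer than $2|\mathcal B|+1$ errors remain, hence at most $2b_h$.
\end{proof}

\end{document}
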